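\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{pro}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{rem}[equation]{Remark}
\DeclareMathOperator{\Sel}{Sel}\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Fitt}{Fitt}\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\tr}{tr}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbf A}\newcommand{\T}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\uO}{\breve{\mathcal O}}
\newcommand{\Zb}{\overline{\Z}_p}\newcommand{\cG}{\mathcal G}
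\newcommand{\cE}{\mathcal E}\newcommand{\cP}{\mathcal P}\newcommand{\cJ}{\mathcal J}
\newcommand{\ff}{\mathbf f}\newcommand{\fg}{\mathbf g}
\newcommand{\n}{\mathfrak n}\newcommand{\p}{\mathfrak p}\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}\newcommand{\rb}{\overline\rho}
\newcommand{\sU}{\mathsf U}\newcommand{\sq}{\mathsf q}\newcommand{\sF}{\mathsf f}

\title{Integral period relations over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an elliptic newform and $F$ any totally real field. At ordinary primes with
non-solvable residual image, and under a mild condition in weight two, we compare the
canonical periods of the base change of $f$ to $F$ with the Manin periods of $f$, up to a
$p$-adic unit. This proves a conjecture of Tilouine and Urban for the two constant signs and
for the product of any two opposite signs. The field $F$ need not be Galois or solvable over
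$\Q$. We deduce the $p$-part of the Bloch--Kato conjecture for the adjoint motive of $f$ over
$F$. The main step is a simultaneous non-vanishing theorem modulo $p$ for twisted $L$-values
of Hilbert modular forms, proved by Eisenstein congruences on unitary groups of large rank.
\end{abstract}

\maketitle

\section{Introduction}

A Hilbert newform can be normalized by its Fourier expansion or by the integral cohomology of
the Hilbert modular variety. Its canonical periods measure the discrepancy between the two.
When the form is the base change $f_F$ of an elliptic newform $f$ to a totally real field $F$
of degree $d$, the corresponding piece of cohomology is expected to be the $d$-th tensor power
of the motive of $f$. The periods of $f_F$ should then be monomials in the Manin periods
$\Omega_f^\pm$. As the algebraic cycles that would explain this are not available, one compares
$L$-values instead:

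1) a twisted critical $L$-value divided by the appropriate period is $p$-integral;

2) the Artin formalism gives multiplicative relations between such values over different fields;

3) if a single twist makes all the normalized values in a relation units, the periods satisfy
the same relation up to a unit.

The third step is the difficult one. Tilouine and Urban \cite[Conjecture 4.3]{TU} conjectured
that, for a character $\epsilon$ of $\{\pm1\}^d$ with $d^+$ plus signs and $d^-$ minus signs,
\begin{equation}\label{conj}
\Omega^\epsilon_{f_F}\sim(\Omega_f^+)^{d^+}(\Omega_f^-)^{d^-},
\end{equation}
where $\sim$ denotes equality up to a $p$-adic unit. The consequence which governs adjoint
$L$-values and congruences is
\begin{equation}\label{conjH}
\Omega^\epsilon_{f_F}\Omega^{-\epsilon}_{f_F}\sim(\Omega_f^+\Omega_f^-)^d .
\end{equation}
For real quadratic fields it goes back to Hida \cite{H94,H99}. Tilouine and Urban proved
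\eqref{conj}, under suitable hypotheses, when $d^+=d^-$ and $F$ is Galois of $2$-power degree.
Lv and Xie \cite{LX} have studied quadratic extensions of totally real fields. The same question
arises in the work of Bouganis \cite{Bou} on non-abelian congruences. The non-vanishing theorems
used in \cite{TU} are the anticyclotomic ones \cite{Va,CH,Hu}. They concern self-dual twists, and
so they do not apply once a character of order greater than two appears.

Here we treat arbitrary totally real fields, at ordinary primes.

\medskip
We fix a prime $p\ge5$ and an isomorphism $\C\cong\overline\Q_p$, so that every complex number has
a valuation $\val$. Let $\cO$ be the ring of integers of a large enough finite extension of $\Q_p$,
with uniformizer $\varpi$ and residue field $\F$. Let $f\in S_k(\Gamma_0(N))$ be a newform of even
weight $k\ge2$. Its base change $f_F$ exists for every totally real $F$, by Dieulefait
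\cite[Theorem 1.2]{Di}. The periods are defined in Section~\ref{sec:per}.

\begin{thm}\label{A}
Let $F$ be a totally real field of degree $d$ and discriminant $D$. Assume that $p\nmid ND$, that
$f$ is ordinary at $p$, and that $\rb_f$ has non-solvable image. If $k=2$, assume also that
$a_p(f)^{2r}\not\equiv1\pmod\varpi$, where $r$ is the residue degree of $p$ in the Galois closure
of $F$. Then:
\begin{itemize}
\item[(i)] $\Omega_{f_F}^{(+,\dots,+)}\sim(\Omega_f^+)^d$ and
$\Omega_{f_F}^{(-,\dots,-)}\sim(\Omega_f^-)^d$;
\item[(ii)] the relation \eqref{conjH} holds for every $\epsilon$.
\end{itemize}
\end{thm}

\begin{rem}
By (ii), the relation \eqref{conj} also holds whenever an automorphism of $F$ takes $\epsilon$ to
$-\epsilon$. We do not prove \eqref{conj} for general mixed signs, and we prove nothing at
non-ordinary primes.
\end{rem}

The Taylor--Wiles method expresses the adjoint Selmer group over $F$ in terms of the automorphic
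periods of $f_F$. Theorem~\ref{A} replaces them by the motivic ones. We use the Selmer groups, the
factor $\Gamma(\Ad f,s)$ and the notion of $N$-minimality of \cite{TU}.

\begin{thm}\label{B}
In the situation of Theorem~\ref{A}, assume moreover that $p>k$, that $(N,D)=1$, that $\rho_f$ is
$N$-minimal, and that $p$ divides neither $\#(\cO_F/N)^\times$ nor the class number of $F$. Then
$$\Fitt_\cO\Sel_F(\Ad\rho_f)=
\Big(\frac{\Gamma(\Ad f,1)^d\,L(\Ad f_F,1)}{(\Omega_f^+\Omega_f^-)^d}\Big).$$
If $F/\Q$ is Galois of degree prime to $p$, then for every representation $\sigma$ of $\Gal(F/\Q)$
with rational character,
$$\Fitt_\cO\Sel_\Q(\Ad\rho_f\otimes\sigma)=
\Big(\frac{\Gamma(\Ad f,1)^{\dim\sigma}L(\Ad f\otimes\sigma,1)}
{(\Omega_f^+\Omega_f^-)^{\dim\sigma}}\Big).$$
\end{thm}

\begin{cor}\label{EC}
Let $E/\Q$ be a semistable elliptic curve with N\'eron periods $\Omega_E^\pm$. Let $F$ be a totally
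real field of degree $d$, unramified at the bad primes of $E$. For a set of primes $p$ of density one,
$$\#\Sel_F(\Ad T_pE)\sim\frac{L(\Ad E_{/F},1)}{(\pi\,\Omega_E^+\Omega_E^-)^d}.$$
\end{cor}

We now state the result that takes the place of step 3). Let $\ff$ be a Hilbert newform over a totally
real field $F$, of level $\n$, even parallel weight $k\ge2$ and trivial character. We call $p$
\emph{admissible} for $\ff$ if
\begin{itemize}
\item $p$ is unramified in $F$ and prime to $\n$;
\item $a_\p(\ff)$ is a unit for all $\p\mid p$, and $a_\p(\ff)^2\not\equiv1\pmod\varpi$ if $k=2$;
\item $\rb_\ff$ has non-solvable image.
\end{itemize}
For a Hecke character $\chi$ of finite order and sign $\epsilon$, put
$L^*(\ff\otimes\chi)=(2\pi)^{-d}L(\ff\otimes\chi,1)/\Omega_\ff^\epsilon$. Dirichlet characters are
viewed as characters of $F$ through the norm.

\begin{thm}\label{C}
Consider finitely many triples $(F,\ff,\chi)$, where $p$ is admissible for $\ff$ and $\chi$ has
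finite order and is unramified at $p$. There is a sequence of even Dirichlet characters $\psi_m$,
of conductor prime to $p$, such that for every triple
$$\lim_{m\to\infty}\val L^*(\ff\otimes\chi\psi_m)=0 .$$
\end{thm}

The values are not shown to be units. Valuations tending to zero are enough, because a ratio of
periods does not depend on $m$.

\medskip
The proof is an Eisenstein congruence argument, in the line of Skinner--Urban \cite{SU} and Wan
\cite{Wan} on $U(2,2)$, used to bound an $L$-value by a Selmer group which is known to be small.
It has three parts.

First, we take $\psi_m$, up to a fixed twist, of $p$-power order and ramified at a bounded number of
primes $q\equiv1\pmod{p^m}$. Such horizontal families were considered by Mazur--Tate \cite{MT} and
Kriz--Nordentoft \cite{KN}. We choose the primes, in the manner of Kolyvagin and Taylor--Wiles, so
that the relevant Selmer groups stay bounded.

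Second, we need a Klingen Eisenstein series which is non-zero modulo $p$. This is where \cite{SU} and
\cite{Wan} use anticyclotomic non-vanishing. We avoid it by working on $U(n,n)$ with $n$ large. As in
B\"ocherer \cite{Bo} and Ikeda \cite{Ik}, a Fourier coefficient is the Petersson product of the cusp
form with the product of an Eisenstein series and a theta series of rank $n$. Mumford's theorem on
theta constants and the Cartier operator show that, for large $n$, these products detect every
ordinary eigenform modulo $p$.

Third, we descend from $U(n,n)$ to $U(1,1)$ by Siegel operators, and find the $L$-value at the bottom.
A gain in divisibility at any step gives a congruence with cusp forms. A lattice argument going back to
Ribet and Wiles (see \cite{BC}) then contradicts the bound on Selmer groups. We pass to the limit in
$m$ with an ultrafilter, as in \cite{Sc}.

\medskip
Section 2 is algebraic and constructs the horizontal families. Section 3 defines the periods and
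explains how to change the weight. Section 4 contains the Eisenstein congruences. The results above
are deduced in Section 5.

\section{The formalism of horizontal families}

Let $M/\Q$ be a finite Galois extension containing $\mu_p$ and an imaginary quadratic field $K_0$.
Fix a prime $\ell\nmid 2p[M:\Q]$, and a Dirichlet character $\chi_0$ of order $\ell$ and conductor
prime to $p$, with $\chi_0(p)\neq1$. Let $S$ be a finite set of primes, not containing $p$, which
contains all other primes at which $M$ or $\chi_0$ is ramified. We write $\cG_L$ for the absolute
Galois group of a field $L$, and $\uO$ for the ring of integers of the maximal unramified extension of
$\cO[1/p]$.

\subsection{Non-degenerate sequences}
A \emph{horizontal family} is a sequence of sets $Q_m=\{q_0,\dots,q_s\}$ of primes
$\equiv1\pmod{p^m}$ outside $S$, with $s$ independent of $m$. Put $\Sigma=S\cup Q_m$. Choose
surjections $\log_i\colon\cG_\Q\to\Z/p^m$ of conductor $q_i$. Together they give
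$$[\,\cdot\,]\colon\cG_\Q\longrightarrow\Delta_m=(\Z/p^m)^{s+1}.$$
Let $\gamma_i$ be the standard generators of $\Delta_m$, and $T_i=\gamma_i-1$. A sequence
$D_m\in\uO[\Delta_m]$, or its reduction modulo $\varpi$, is \emph{non-degenerate} if for some $C$ we
have $D_m\notin(\varpi)+(T_0,\dots,T_s)^C$ for all large $m$. Products of non-degenerate sequences are
non-degenerate.

\begin{lem}\label{line}
Let finitely many non-degenerate sequences be given. There are powers $b_0,\dots,b_s$ of $p$ and an
infinite set of integers $m$, on which the images of these sequences in $\overline\F_p[T]/T^{p^m}$
under $T_i\mapsto T^{b_i}$ have bounded order of vanishing. Let $\zeta_m$ have order $p^m$, and define
$\psi_m(\gamma_i)=\zeta_m^{b_i}$. Then $\val\psi_m(D_m)\to0$ on this set, for each given sequence.
\end{lem}

\begin{proof}
It suffices to treat the product $D_m$ of the sequences. Taking the ultraproduct of the coefficients
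modulo $\varpi$, along a non-principal ultrafilter, gives a non-zero power series over a field. If
$b_0\gg b_1\gg\dots\gg b_s$, its lexicographically least monomial is the only one of least weighted
degree, say $c$. Hence, for infinitely many $m$, we have $\psi_m(D_m)=\sum a_i(\zeta_m-1)^i$ with
$a_i\in\uO$, with $\varpi\mid a_i$ for $i<c$, and with $a_c$ a unit. For large $m$ the valuation is
$c\val(\zeta_m-1)$.
\end{proof}

We say that such characters $\psi_m$ are \emph{adapted} to the given sequences.

\subsection{Selmer groups}
Let $\mathcal W$ be a finite set of absolutely irreducible representations of $\cG_\Q$ over $\F$, each
the twist by $\chi_0^{-1}$ or $\chi_0^{-2}$ of a representation of $\Gal(M/\Q)$. Suppose that each
$W\in\mathcal W$ is given with a $\cG_{\Q_p}$-stable subspace $W^+$ such that
\begin{equation}\label{core}
\dim W^+\le\dim H^0(\mathbb R,W).
\end{equation}
Put $W^-=W/W^+$ and $W^*=\Hom(W,\mu_p)$. As $\chi_0(p)$ has order $\ell$, the groups $H^0(\Q_p,\cdot)$
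and $H^2(\Q_p,\cdot)$ vanish on all subquotients of $W$. For a finite $\F[\Delta_m]$-module $A$, put
$$\Sel(W\otimes A)=\Ker\big(H^1(\Z[1/p\Sigma],W\otimes A)\to H^1(\Q_p,W^-\otimes A)\big).$$
By the vanishing of $H^0$, this is left exact in $A$. It therefore equals
$\Hom_{\F[\Delta_m]}(X_{W,m},A)$ for a finite module $X_{W,m}$.

\begin{pro}\label{sel}
There is a horizontal family such that:
\begin{itemize}
\item[(a)] $q_0$ splits in $K_0$, $\chi_0(q_0)\ne1$, and $q_1,\dots,q_s$ split completely in $M$;
\item[(b)] $\log_0(q)\not\equiv0\pmod p$ for all $q\in\Sigma\setminus\{q_0\}$;
\item[(c)] for each $W\in\mathcal W$, the ideals $\Fitt(X_{W,m})\subset\F[\Delta_m]$ contain a
non-degenerate sequence.
\end{itemize}
\end{pro}

\begin{proof}
By Kummer theory and Chebotarev's theorem, we can choose $q_0\equiv1\pmod{p^m}$, split in $K_0$, with
$\chi_0(q_0)\neq1$, and such that no prime of $S$ is a $p$-th power modulo $q_0$. Then
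$H^\bullet(\Q_{q_0},W)=0$ for all $W\in\mathcal W$.

Fix $W$. Let $\mathcal S\subset\Sel(W)$ be the space of classes unramified outside $p$, and let
$\mathcal S^*\subset H^1(\Q,W^*)$ be the dual Selmer group. They do not depend on $m$. The
Greenberg--Wiles formula and \eqref{core} give $\dim\mathcal S\le\dim\mathcal S^*$.

Let $M_m$ be the compositum of $M(\mu_{p^m})$ and the field of $\chi_0$. A central element of order
$\ell$ in $\Gal(M_m/\Q)$ acts on $W$ and $W^*$ by distinct non-trivial scalars. So $W\not\cong W^*$,
and restriction to $\cG_{M_m}$ is injective on $\mathcal S$ and $\mathcal S^*$. It follows that the
image of $\cG_{M_m}$ spans $\Hom(\mathcal S,W)\oplus\Hom(\mathcal S^*,W^*)$ over $\F$. For
$g\in\cG_{M_m}$ put $B_g(x,y)=\langle x(g),y(g)\rangle$. The identity
$$(B_{gh}-B_g-B_h)(x,y)=\langle x(g),y(h)\rangle+\langle x(h),y(g)\rangle$$
shows that the $B_g$ span all bilinear forms on $\mathcal S\times\mathcal S^*$. Choose a set $Q_W$ of
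$\dim\mathcal S\cdot\dim\mathcal S^*$ primes, split completely in $M_m$, whose Frobenius elements give
a basis $(B_q)_{q\in Q_W}$ of these forms. We may also require $\log_0(q)\equiv1\pmod p$, since the
other conditions involve only fields unramified at $q_0$. We take the sets $Q_W$ disjoint, and let
$Q_m$ be their union with $\{q_0\}$. Then (a) and (b) hold.

For $q=q_i\in Q_W$, the classes $\log_0$ and $\log_i$ form a basis of $H^1(\Q_q,\F_p)$. Their cup
product has an invariant $u_q\ne0$. A local class $x$ with values in $W$ or $W^*$ can be written
$a_q(x)\log_0+b_q(x)\log_i$. Choose $t_q\in\overline\F_p^\times$ such that $\sum_{Q_W}u_qt_qB_q$ has
zero left kernel. For $\lambda\in\overline\F_p$, let $A=\F'[T]/T^{p^m}$, with $\F'$ a large finite
field. Let $\F[\Delta_m]$ act on $A$ by $T_0\mapsto\lambda T$, by $T_i\mapsto t_{q_i}T$ for
$q_i\in Q_W$, and by $T_i\mapsto0$ for the other indices. We claim that, for all but finitely many
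$\lambda$, the length of $\Sel(W\otimes A)$ is bounded independently of $m$. This implies (c), since
Fitting ideals commute with base change.

Let $q\in\Sigma$ lie outside $Q_W\cup\{q_0\}$. By (b), for almost all $\lambda$, Frobenius at $q$ acts
on $A$ by $1+cT+\cdots$ with $c\neq0$. Then $H^1(\Q_q,W\otimes A)$ has length at most $2\dim W$. It is
therefore enough to bound the submodule $Z(A)\subset\Sel(W\otimes A)$ of classes unramified at these
primes. We have $Z(A)[T^i]=Z(A/T^i)$, and $Z(A/T)$ has bounded dimension. It remains to show that the
reduction map $Z(A/T^2)\to Z(A/T)$ is zero, since then $Z(A)=Z(A)[T]$.

A class $x$ in the image has zero cup product with $\lambda\log_0+\sum t_{q_i}\log_i$. At $q\in Q_W$
this reads
$$t_q\,a_q(x)=(\lambda+c_q)\,b_q(x),$$
with $c_q$ independent of $\lambda$. If these equations have a non-zero solution for infinitely many
$\lambda$, they have a polynomial solution $x_0\lambda^e+x_1\lambda^{e-1}+\cdots$ with $x_0\ne0$.
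Comparing coefficients gives $b_q(x_0)=0$ and $b_q(x_1)=t_qa_q(x_0)$. Thus
$x_0\in\mathcal S\otimes\overline\F_p$. For $y\in\mathcal S^*$, the reciprocity law applied to
$x_1\cup y$ gives $\sum u_qt_qB_q(x_0,y)=0$. Hence $x_0=0$, a contradiction.
\end{proof}

\begin{cor}\label{bounded}
Suppose that the $\psi_m$ are adapted to the sequences in \textup{(c)}. Let $\Delta_m$ act on
$A=\F[T]/T^t$, with $t\le p^m$, by $\gamma_i\mapsto(1+T)^{ub_i}$, where $p\nmid u$. Then
$\dim\Sel(W\otimes A)$ is bounded independently of $m$ and $t$.
\end{cor}

\begin{proof}
For $u=1$, the Fitting ideal of $X_{W,m}\otimes\F[T]/T^{p^m}$ contains a fixed power of $T$. The
other values of $u$ differ by an automorphism of the ring $A$.
\end{proof}

\section{Periods and congruence ideals associated to Hilbert cusp forms}\label{sec:per}

\subsection{Definition of the periods}
Let $p$ be admissible for a newform $\ff$ of weight $k$ and level $\n$ over $F$. Let $X_F$ be the
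Hilbert modular orbifold of level $U_0(\n)$. Its isotropy groups have order prime to $p$, since
$[F(\mu_p):F]>2$. For even $\kappa$, let $V_\kappa=\bigotimes_\tau\cO[X_\tau,Y_\tau]_{\kappa-2}$. Let
$H_\kappa$ be the ordinary part of $H^d(X_F,V_\kappa)$, localized at the maximal ideal $\mathfrak m$ of
$\rb_\ff$. As $\rb_\ff$ has non-solvable image, the cohomology localized at $\mathfrak m$ is
concentrated in degree $d$ and agrees with the compactly supported cohomology, at every level and with
torsion coefficients \cite{CT}. In particular $H_\kappa$ is free over $\cO$. It is the sum of its
eigenspaces $H_\kappa^\epsilon$ under the group $\{\pm1\}^d$ of partial complex conjugations.

Let $\fg$ be a normalized newform of level $\n$ and trivial character occurring in $H_\kappa$, with
coefficients in $\cO$. Let $\delta_\fg^\epsilon$ be a basis of its eigenspace in $H_\kappa^\epsilon$,
and let $\omega^\epsilon(\fg)$ be the $\epsilon$-component of
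$\fg(z)\prod_\tau(X_\tau-z_\tau Y_\tau)^{\kappa-2}dz_\tau$. As in \cite[\S4.1]{TU}, the period is
defined by
$$\omega^\epsilon(\fg)=\Omega_\fg^\epsilon\,\delta_\fg^\epsilon .$$
For $F=\Q$ these are the Manin periods. We put
$\Lambda(\fg\otimes\chi,s)=((2\pi)^{-s}\Gamma(s))^dL(\fg\otimes\chi,s)$.

Let $\chi$ have finite order and sign $\epsilon$, and be unramified at $p$. Define
$D^*(\fg\otimes\chi)$ like $L^*(\fg\otimes\chi)$, but with the Dirichlet series
$\sum\chi(\mathfrak b)a_{\mathfrak b}(\fg)N\mathfrak b^{-s}$. The two differ by Euler factors at primes
dividing $\n$. Consider the modular symbol of $\chi$: one takes the coefficient of
$\prod X_\tau^{\kappa-2}$, integrates it over the torus cycles indexed by the narrow ray class group,
and sums against $\chi$. This is a $\Zb$-valued linear form on $H_\kappa$. Its value on
$\delta^\epsilon_\fg$ is $D^*(\fg\otimes\chi)$, up to a Gauss sum and other units \cite[\S8]{H94}. Hence
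\begin{equation}\label{int}
\val D^*(\fg\otimes\chi)\ge0 .
\end{equation}

Petersson products are integrals against $\prod y_\tau^{\kappa-2}dx_\tau dy_\tau$, summed over the
connected components and not divided by the volume. Let $e_\fg$ be the projector onto $\fg$. Let
$\eta_\fg$ be its denominator in the full Hecke algebra of cusp forms on $X_F$, and let
$\eta_\fg^\epsilon$ be its denominator on $H_\kappa^\epsilon$. Put
$\cP_\fg=\langle\fg,\fg\rangle/\eta_\fg$. The Hecke algebra is dual to the integral cusp forms
\cite[\S5]{H88}, so
\begin{equation}\label{pet}
\{\langle g,\fg\rangle:\ g\text{ a cusp form on $X_F$ with coefficients in }\uO\}=\cP_\fg\,\uO .
\end{equation}

\begin{lem}\label{poinc}
We have $\Omega_\fg^\epsilon\Omega_\fg^{-\epsilon}\sim\langle\fg,\fg\rangle/\eta_\fg^\epsilon$. In
particular $\val(\Omega_\fg^\epsilon\Omega_\fg^{-\epsilon})\ge\val\cP_\fg$.
\end{lem}

\begin{proof}
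Normalize the pairing on each factor of $V_\kappa[1/p]$ by
$[(X-zY)^{\kappa-2},(X-z'Y)^{\kappa-2}]=(z-z')^{\kappa-2}$. The dual lattice $V_\kappa^\vee$ is contained
in $V_\kappa$ and contains $\prod X_\tau^{\kappa-2}$. The diagonal matrix defining $T_p$ multiplies every
other monomial by a positive power of $p$. So $T_p$ is nilpotent on the cohomology of
$V_\kappa/V_\kappa^\vee$. Poincar\'e duality, twisted by the Atkin--Lehner involution, is therefore a
perfect pairing between $H_\kappa^\epsilon$ and $H_\kappa^{-\epsilon}$. By \cite[Proposition 2.3]{TU},
$[\delta_\fg^\epsilon,\delta_\fg^{-\epsilon}]\sim\eta_\fg^\epsilon$. Finally
$[\omega^\epsilon(\fg),\omega^{-\epsilon}(\fg)]\sim\langle\fg,\fg\rangle$, and $\eta_\fg^\epsilon$
divides $\eta_\fg$.
\end{proof}

\subsection{Change of weight}

\begin{lem}\label{weight}
Let $r$ be large, and let $\kappa>k$ satisfy $\kappa\equiv k\pmod{(p-1)p^r}$. There is a newform $\fg$ of
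level $\n$ and trivial character occurring in $H_\kappa$, with coefficients in $\cO$, such that:
\begin{itemize}
\item[(i)] $\eta_\fg^\epsilon\sim\eta_\ff^\epsilon$ for all $\epsilon$;
\item[(ii)] if $\val D^*(\fg\otimes\chi)<\val\varpi$, then
$\val D^*(\ff\otimes\chi)\le\val D^*(\fg\otimes\chi)$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\lambda_\p$ and $\lambda'_\p$ for the unit and non-unit roots of a Hecke polynomial at $\p\mid p$.
Restrict classes to level $\n p^r$, take the coefficient of $\prod X_\tau^{\kappa-2}$ modulo $p^r$, and
apply the ordinary projector. By Hida's theorem on independence of the weight \cite[\S8]{H88}, this
identifies both $H_\kappa/p^r$ and $H_k/p^r$ with the same ordinary cohomology group of level $\n p^r$.

For $k=2$, one has to check that $H_2$ maps isomorphically to its analogue at level $\n p$. The two have
the same rank, because a form that is new at $\p$ would have $U_\p^2\equiv1$. The composite with a
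degeneracy trace has eigenvalues $\prod_\p(\lambda_\p-\lambda'_\p/N\p)$ up to units, and these are units
because $a_\p^2\not\equiv1$. This proves the assertion.

Choose a Hecke operator prime to $\n p$ which acts on $H_k$ as $\varpi^ae_\ff$. For large $r$, it has
exactly one eigenvalue close to $\varpi^a$ on each $H_\kappa^\epsilon$. This eigenvalue is simple, and its
projector is as close to $e_\ff$ as we wish. It belongs to an eigenform $\fg$ defined over $\cO$, which is
new because the eigenvalue is simple. The character of $\fg$ is a class group character close to $1$,
hence trivial. This gives (i), and $\delta_\fg^\epsilon\equiv\delta_\ff^\epsilon\pmod\varpi$ for suitable
bases.

The modular symbol of $\chi$ is defined on the common group of level $\n p^r$. Evaluating it gives, up to
a unit,
$$D^*(\fg\otimes\chi)\equiv\prod_{\p\mid p}\big(1-\chi(\p)\lambda'_\p(\ff)/N\p\big)\,D^*(\ff\otimes\chi)
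\pmod{\varpi\Zb}.$$
The factors of the product are integral, so (ii) follows.
\end{proof}

\section{Eisenstein congruences on unitary groups}

\subsection{Main result of the section}\label{setting}
Consider the triples $(F,\ff,\chi)$ of Theorem~\ref{C}. Choose a prime $D_0>3$, congruent to $3$ modulo
$4$ and unramified in all the fields $F$, such that $p$ splits in $K_0=\Q(\sqrt{-D_0})$. For each triple
put $K=FK_0$, with the CM type induced from $K_0$, and let $\alpha$ be the quadratic character of $K/F$.
Let $M$ be a finite Galois extension containing $\mu_p$, the fields $K$, and the fields cut out by the
$\rb_\ff$ and the $\chi$. Choose $\ell$, $\chi_0$ and $S$ as in Section 2. We require that $S$ contain $2$
and the primes below the levels, and that the places above $S$ generate the class group of each $K$.

Let $\chi_p$ be the cyclotomic character and $\omega$ its reduction. Let $\mathcal W$ be the set of
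irreducible constituents of the representations
\begin{equation}\label{W}
\Ind_K^\Q(\rb_\ff\otimes\chi^{-1}\chi_0^{-1}\omega^a),\qquad
\Ind_K^\Q(\chi^{-2}\chi_0^{-2}\omega^a)\qquad(a\in\Z).
\end{equation}
For the first kind, $W^+$ is induced by the ordinary filtrations. For the second, $W^+=0$.

Let us check \eqref{core} for the first kind. By Dickson's classification, $\rb_\ff$ keeps a non-solvable
image over the Galois closure $\widetilde F$ of $F$: the image of $\cG_{\widetilde F}$ is normal and
contains the non-scalar image of a complex conjugation. So $W|_{\cG_{\widetilde F}}$ is a sum of odd
irreducible representations of dimension two. On each of them, inertia at $p$ acts through the two
characters $\omega^{a+k-1}$ and $\omega^a$, which are distinct since $k$ is even. Both sides of
\eqref{core} thus equal $\frac12\dim W$.

Fix a horizontal family as in Proposition~\ref{sel}. In the rest of the section we work with one triple,
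and with a form $\fg$ of weight $\kappa$ as in Lemma~\ref{weight}. We also write $S$ and $\Sigma$ for the
places above these sets.

\begin{thm}\label{main}
If $\kappa$ is large enough, there is a non-degenerate sequence $D_m$ with the following property. Let
$\psi_m$ be adapted to $D_m$, to the sequences of Proposition~\ref{sel}\textup{(c)}, and to the sequences
$[q]-1$ for $q\in S$. Put $\nu=\chi\chi_0\psi_m$. Then
$$\limsup_m\ \val\frac{\Lambda(\fg\otimes\nu,1)\,\Lambda(\fg\otimes\nu\alpha,1)}{\cP_\fg}\le0 .$$
\end{thm}

For such $\psi_m$ and for $v\in S$, the order of $\psi_m(Nv)$ tends to infinity. Hence
\begin{equation}\label{poly}
\val P(\psi_m(Nv))\longrightarrow0
\end{equation}
for every fixed $P\in\Zb[X]$ having a unit coefficient.

\subsection{Integral forms and Galois representations}
Let $G_j=U(j,j)$ be the quasi-split unitary group of $K/F$. Write $m(a)=\diag(a,{}^t\bar a^{-1})$ and $n(b)$
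for the usual elements of its Siegel parabolic. Put $H=G_1$, with Borel subgroup $B$. For even $\kappa$, a
form of weight $\kappa$ on $G_j$ is a holomorphic automorphic form with automorphy factor
$$J(g,Z)=\prod_\tau\det(g_\tau)^{-\kappa/2}\det(C_\tau Z_\tau+D_\tau)^\kappa .$$
All levels are maximal outside $\Sigma$, and neat after shrinking at $S$.

Each $g\in G_j(\A_f^p)$ gives a classical form $\sum_\beta c(\beta,g)\,\mathbf e(\tr\beta Z)$. We call a form
\emph{integral} if all $c(\beta,g)$ lie in $\Zb$. The Shimura variety is a union of components of a PEL
moduli space which is smooth at $p$. The integral forms are the sections of the $\kappa/2$-th power of the
determinant of the Hodge bundle. In particular they span all forms, and integrality may be tested at one
cusp of each component. The Hasse invariant has weight $2(p-1)$, and all its expansions equal $1$. For these
facts, see \cite[Chapter 8]{H04} and \cite{La}.

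Let $w\notin\Sigma$ be a place of $K$ above a rational prime split in $K_0$, and put $q=Nw$. The local group
is $\GL_{2j}(K_w)$. Let $T_{w,i}$ be $q^{i(\kappa/2-j)}$ times the double coset of
$\diag(\varpi_w1_i,1_{2j-i})$. The \emph{Hecke polynomial} is
$$\sum_i(-1)^iq^{i(i-1)/2}T_{w,i}Y^{2j-i}.$$
Its roots are the Satake parameters multiplied by $q^{(\kappa-1)/2}$. We use all the $T_{w,i}$ when
$w\nmid p$, and those with $i\le j$ when $w\mid p$.

\begin{lem}\label{lift}
Let $\mathcal F$ be an integral form of weight $\kappa\ge2j$ on $G_j$, with a unit coefficient, which is an
eigenform for these operators. Let $\fa\ni p$ be a principal ideal of $\Zb$ containing $c(\beta,g)$ for all
$g$ and all singular $\beta$. For all large $\kappa'\equiv\kappa\pmod{2(p-1)}$, the eigenvalues of
$\mathcal F$ define a homomorphism from the Hecke algebra of cusp forms of weight $\kappa'$ to $\Zb/\fa$.
\end{lem}

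\begin{proof}
Modulo $\fa$, the form $\mathcal F$ vanishes along the boundary of a toroidal compactification. The higher
direct images of the cuspidal sheaf on the minimal compactification vanish \cite{LS}, and the determinant of
the Hodge bundle is ample there. So the product of $\mathcal F$ with a large power of the Hasse invariant
lifts to an integral cusp form of weight $\kappa'$. This cusp form has the same coefficients as $\mathcal F$
modulo $\fa$.

It remains to see that the operators act on Fourier coefficients by integral formulas which, modulo $p$,
depend only on $\kappa$ modulo $2(p-1)$. This is clear if $w\nmid p$. If $w\mid p$, use block upper
triangular representatives, and let $b$ be the valuation of the determinant of the lower diagonal block. The
automorphy factor contributes $q^{-(i-2b)\kappa/2}$, times the $\kappa/2$-th power of a rational $p$-adic
unit. The sum over the upper right block contributes $q^{(i-b)(j-b)}$ or $0$. With the normalizing factor,
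the total power of $q$ is $q^{b(\kappa-j-i+b)}$. This is $1$ for $b=0$, and is divisible by $p$ for $b>0$.
\end{proof}

Let $\pi$ be generated by a cuspidal eigenform of weight $\kappa'\ge2j$. By
\cite[Theorem 2.3.3]{ACC}, after dualizing and twisting, there is a representation
$\varrho_\pi\colon\cG_K\to\GL_{2j}(\overline\Q_p)$ with the following properties. It is unramified outside
$\Sigma$ and $p$. For $w\nmid p$ as above, the characteristic polynomial of arithmetic Frobenius is the Hecke
polynomial. For $w\mid p$ it is crystalline, and the Hecke polynomial is the characteristic polynomial of the
crystalline Frobenius of its dual. If $\chi_p$ has weight $1$, its Hodge--Tate weights at every embedding are
\begin{equation}\label{HT}
0,\dots,j-1,\qquad\kappa'-j,\dots,\kappa'-1 .
\end{equation}

\subsection{Theta series modulo $p$}
Let $\xi_0$ be a Hecke character of $K$ of infinity type $z^{-1}$, unramified outside $D_0$, whose restriction
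to $\A_F^\times$ is $\alpha|\cdot|^{-1}$. One can compose a canonical character of $K_0$ with the norm. It
defines a Weil representation of $H$ on Schwartz functions on $K^n$, for the hermitian form
$xx^*=\sum x_i\bar x_i$:
$$(n(b)m(a)\phi)(x)=\mathbf e(bxx^*)\,\xi_0(\bar a)^{-n}\phi(xa).$$
Away from $p$ it preserves $\uO$-valued functions. Complete an $\uO$-valued Schwartz function $\phi$ on
$K_S^n$ by the standard functions at the other places. We obtain an integral theta series $\theta(\phi)$ of
weight $n$. It is a sum of products of $n$ theta series of rank one.

The Shimura variety $X$ of $H$, at a level which is small at $S$ and maximal elsewhere, is a disjoint union
of Hilbert modular varieties $\Gamma_i\backslash\mathfrak h^d$ with $\Gamma_i\subset\SL_2(F)$. By the choice
of $S$, its components are represented by elements $m(a_i)$ with $a_i\in K_S^\times$. We view forms on $H$ as
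tuples of Hilbert modular forms, and use their expansions at these cusps. Let $X^*$ be the special fibre of
the minimal compactification, and let $\underline\omega$ be the line bundle of weight one. Put
$\mathcal A=\bigoplus_tH^0(X^*,\underline\omega^t)$.

\begin{lem}\label{mumford}
There are arbitrarily small levels at $S$ with the following property. Let
$\mathcal T=\bigoplus\mathcal T_n\subset\mathcal A$ be the subalgebra generated by the theta series of rank
one. Then there is a form $h_0$, non-zero on each component, such that $h_0\mathcal A\subset\mathcal T$.
\end{lem}

\begin{proof}
Regard $K^2$ as a symplectic space of dimension $4d$ over $\Q$. Let $r$ be a product of high powers of the
primes of $S$. Take the level of $X$ to be the inverse image of the Igusa level $(r^2,2r^2)$. Forgetting the
action of $K$ maps $X$ to the Siegel moduli space $\mathfrak A$ of that level.

This map is unramified, by the rigidity of endomorphisms. For large $r$ it is also injective on geometric
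points, because an endomorphism of bounded Rosati norm is determined by its action on the $r^2$-torsion. By
Mumford \cite[\S6]{Mu}, the theta constants of level $r^2$ have no common zero on $\mathfrak A$, and they
immerse it in projective space in every characteristic prime to $r$.

The Weil representation of $H$ is the restriction of that of the metaplectic group. So on the generic fibre
of $X$, these theta constants are the $\theta(\phi)$ with $\phi$ a function on $r^{-1}\cO_K/r\cO_K$, up to a
common nowhere vanishing factor. The constant term of $\theta(\phi)$ at the cusp $g\in H(F_S)$ is $(g\phi)(0)$.
As $B\backslash H(F_S)$ is compact, for large $r$ one of these constant terms is a unit at each cusp. Hence the
common factor is invertible on the special fibre as well, and the $\theta(\phi)$ have no common zero on $X^*$.

As $\underline\omega$ is ample, they define a finite morphism on $X^*$. It is injective and unramified away
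from the cusps, so it is birational onto its image. Thus $\mathcal A$ is a finite birational extension of
$\mathcal T$, and we take $h_0$ in its conductor.
\end{proof}

Fix such a level. Let $\sq$ be an even power of $p$, with $\sqrt\sq\equiv1$ modulo the levels of the
$\Gamma_i$, and such that the objects below are defined over $\F_\sq$. We identify forms modulo $p$ which
differ by a power of the Hasse invariant of weight $p-1$. Let $\sU$ be the operator
$c(\beta)\mapsto c(\sq\beta)$ on expansions. Under the Kodaira--Spencer isomorphism, $\sU$ is an iterate of
the Cartier operator. In particular, it sends cusp forms of weight $2+\sq a$ to cusp forms of weight $2+a$.
The proof of the next proposition is the usual argument for the $F$-regularity of smooth varieties.

\begin{pro}\label{span}
Let $h_1\in\mathcal A$ have weight $\equiv k-1\pmod{p-1}$ and be non-zero on each component. There are
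integers $t$ and $n\ge2$, with $n\equiv1\pmod{p-1}$, with the following property. For every cusp form
$g\in\mathcal A$ of weight $\equiv k\pmod{p-1}$, some iterate $\sU^{t'}g$ lies in $\sU^t(h_1\mathcal T_n)$.
The same integers work if $h_1$ is multiplied by non-zero constants on the components.
\end{pro}

\begin{proof}
We work over $\F_\sq$ and extend scalars at the end. Let $R$ be the ring of the ordinary locus of $X^*$, which
is affine. Let $\mathcal M$ be the finite $R$-module of cusp forms of weight $k$ on this locus. Put
$h=(h_0h_1)^{p-1}\in R$. We have $\sU(a^\sq g)=a\,\sU g$ and $\sU(g^\sq)=g$. So the $\sU^t(h\mathcal M)$ form
an increasing sequence of submodules of $\mathcal M$. Let $\mathcal N$ be its stable value. We claim that
$\mathcal N=\mathcal M$.

At a closed point which is not a cusp, choose parameters $x_1,\dots,x_d$. For large $t$ we have
$h\notin(x_1^{\sq^t},\dots,x_d^{\sq^t})$. Then $h$ is part of a basis of the local ring over its subring of
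$\sq^t$-th powers. As the Cartier operator generates the dual module, $\sU^t(hg)$ is a local generator for
some $g$. So $\mathcal M/\mathcal N$ is supported at the cusps. For $g\in\mathcal M$, the function $g^{p-1}$
vanishes at the cusps. Hence $g^{\sq^u}\in\mathcal N$ for large $u$, and
$g=\sU^u(g^{\sq^u})\in\mathcal N$. This proves the claim.

By the effect of $\sU$ on weights, every $g$ has an iterate in a fixed finite-dimensional space of cusp forms
of bounded weight. Each element of this space is $\sU^t(h_1h_0g')$ for some $g'\in\mathcal A$ of weight
$\equiv1-\mathrm{wt}(h_0)\pmod{p-1}$. After multiplication by powers of the Hasse invariant, the forms $h_0g'$
lie in a single $\mathcal T_n$. The last assertion holds because this finite-dimensional space is a direct sum
over the components.
\end{proof}

\subsection{A non-degenerate Petersson product}
For a character $\nu$ of $F$ of finite order, unramified outside $\Sigma$, put
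$$\xi=(\nu\circ N_{K/F})\,|\cdot|_K^{-\kappa/2},\qquad
c_i=\Big(\frac{\Gamma(\kappa-i)}{(2\pi)^{\kappa-i}}\Big)^dL^\Sigma(\kappa-i,\nu^{-2}\alpha^i).$$
We assume $\kappa>2n+2$, so that all series below converge absolutely. For a finite place $v$, let
$\mathcal V_v$ be the space of smooth functions $\Psi$ on $H(F_v)\times K_v^n$, compactly supported in the
second variable, such that
$$\Psi(n(b)m(a)h,x)=\mathbf e(bxx^*)\,\xi(\bar a)^{-1}\,\Psi(h,xa).$$
It is spanned by the functions $s(h)(h\phi)(x)$, where $s$ lies in the principal series induced from
$\xi\xi_0^{-n}$. For $v\nmid p$ the same holds integrally. Complete $\Psi\in\bigotimes_{v\in\Sigma}\mathcal V_v$
by the spherical vectors outside $\Sigma$ and the holomorphic vectors at infinity. Put
$$\Theta(\Psi)(h)=c_n\sum_{\gamma\in B(F)\backslash H(F)}\ \sum_{x\in K^n}\Psi(\gamma h,x).$$
This is a form of weight $\kappa$ on $H$. It is a sum of products $E(s)\theta(\phi)$, where
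$E(s)=c_n\sum_\gamma s(\gamma\,\cdot)$ is an Eisenstein series of weight $\kappa-n$. We also allow $\nu$ to be
the universal character $\chi\chi_0[\,\cdot\,]$, with values in $\uO[\Delta_m]$. In that case objects are
viewed as tuples indexed by the characters of $\Delta_m$.

For $\beta\gg0$, the $\beta$-th coefficient of $E(s)$ at $g\in H(F_\Sigma)$ is a unit times
\begin{equation}\label{coef}
N(\beta)^{\kappa-n-1}\prod_{v\notin\Sigma}\ \sum_{i=0}^{\mathrm{ord}_v\beta}
\big(\nu^{-2}\alpha^n(v)\,Nv^{\,n+1-\kappa}\big)^i
\prod_{v\in\Sigma}\int_{F_v}s_v(w_0\,n(b)g_v)\,\mathbf e(-\beta b)\,db ,
\end{equation}
where $w_0$ is the Weyl element. The integrals are finite sums.

\begin{lem}\label{Theta}
If $\Psi$ has values in $\uO[\Delta_m]$, then so do all the coefficients of $\Theta(\Psi)$.
\end{lem}

\begin{proof}
It suffices to treat $E(s)$. By a partition of unity, we may assume that $s_v(g_0)=0$ for some $v\in S$ and
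some $g_0\in H(F_v)$. The constant term $c_ns(g)$ then vanishes at the cusps $m(a)g_0$, which meet every
component. The other coefficients at these cusps are integral by \eqref{coef}. Now apply the $q$-expansion
principle to each coordinate in the group ring.
\end{proof}

Every $h\in H(\A)$ is a product $gz$ with $g\in\GL_2(\A_F)$ and $z\in\A_K^\times$. Put $\varphi(h)=\fg(g)$,
in the unitary normalization. This is a cusp form of weight $\kappa$ on $H$. Choose the Haar measure on $H(\A)$
which induces the hyperbolic measure on $\mathfrak h^d$, gives volume one to $H(\cO_v)$ for $v\notin\Sigma$,
and gives volume one to an open pro-$q$ subgroup for $v\mid q$ in $\Sigma$. Put
$$\cJ(\Theta)=\cP_\fg^{-1}\int_{H(F)\backslash H(\A)}\Theta(h)\,\overline{\varphi(h)}\,dh .$$

\begin{lem}\label{J}
If $\Theta$ has coefficients in $\uO$, then $\cJ(\Theta)\in\uO$. Take $S$ in place of $\Sigma$, and fix a small
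level. If $\kappa$ is large, some integral cusp form $\Theta$ of that level has $\cJ(\Theta)\in\uO^\times$.
\end{lem}

\begin{proof}
Up to a unit, the integral is a sum of Petersson products, on groups $\Gamma\subset\SL_2(F)$, against
components of $\fg$. Every component of $\fg$ occurs, because $K/F$ is ramified at a finite place. Let
$\Gamma'\supset\Gamma$ be the intersection with $\SL_2(F)$ of the group of such a component. Modulo the centre
it has $2$-power index in that group. The trace preserves integrality. Since $\rb_\fg$ is irreducible, some
Hecke operator kills the Eisenstein series and acts on $\fg$ by a unit. The first assertion now follows from
\eqref{pet}.

For the second, we must show that the trace from $\Gamma$ to $\Gamma'$ is surjective on integral cusp forms of
large weight. We may take $\Gamma$ normal. By ampleness, it is enough to check surjectivity on the completed
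stalks of the minimal compactification. Away from the cusps the stabilizers have order prime to $p$, since
$[F(\mu_p):F]>2$. At a cusp, the translations in $\Gamma'/{\pm\Gamma}$ have order prime to $p$. The remaining
group of units acts freely on the classes of totally positive Fourier indices. In both cases the trace is
surjective.
\end{proof}

Call $x\in K_v^n$ \emph{regular} if its image in each field factor of $K_v$ is non-zero.

\begin{pro}\label{nondeg}
There is an $n$ such that, for all large $\kappa$, one can find $\uO[\Delta_m]$-valued vectors
$\Psi=\bigotimes_{v\in\Sigma}\Psi_v$ for the universal character, with the following properties.
\begin{itemize}
\item[(i)] For $v\in S$, the vector $\Psi_v$ is a Laurent polynomial in $[Nv]$ whose coefficients are
independent of $m$, when restricted to $H(\cO_v)\times K_v^n$.
\item[(ii)] For $v$ above $Q_m$, the function $\Psi_v$ is supported on regular $x$.
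\item[(iii)] The sequence $D_m=\cJ(\Theta(\Psi))\in\uO[\Delta_m]$ is non-degenerate.
\end{itemize}
\end{pro}

\begin{proof}
\emph{The places in $S$.} First take $\nu=\chi\chi_0$, and $S$ in place of $\Sigma$. Let $s_v$ be supported on
the big cell, with $s_v(w_0n(b))$ the characteristic function of $\cO_v$. By \eqref{coef}, the reduction of
$E(s)$ depends only on $\kappa$ and $n$ modulo $p-1$, up to a unit on each component. It is non-zero on each
component, as one sees by taking for $\beta$ a highly divisible $S$-unit. Call it $h_1$ when $\kappa\equiv k$
and $n\equiv1$. Fix a level as in Lemma~\ref{mumford}, small enough for $h_1$ and $\varphi$. Fix $n$ as in
Proposition~\ref{span}. Then take $\kappa$ large.

On integral forms of weight $\kappa$, the operator $\sU$ is the reduction of the Hecke operator $T(\sq)$. This
operator is self-adjoint, and it acts on $\varphi$ by a unit because $\fg$ is ordinary. So it multiplies $\cJ$
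by a unit. Apply Proposition~\ref{span} to the cusp form of Lemma~\ref{J}. We obtain $\phi$ such that
$\cJ(E(s)\theta(\phi))$ is a unit. By linearity, we may take $\phi$ to be a pure tensor. This defines
$\Psi_v$ for $v\in S$.

\emph{The places above $Q_m$.} Let $\q=ww^c$ be such a place, and suppose for the moment that $\nu$ is
unramified at $\q$. Let $\Psi^0\in\mathcal V_\q$ be the spherical vector, and let $P(Y)$ be the Hecke polynomial
of $H$ at $w$. Put $y_1=\nu(\q)N\q^{\kappa-1}$ and $y_2=\nu(\q)^{-1}$.

Restriction to $x_w=0$ maps $\mathcal V_\q$ to a representation induced from the diagonal torus, in which one
factor of the torus acts by a fixed character. The same holds for $x_{w^c}=0$, with the other factor. By the
Satake isomorphism, one of the operators $P(y_i)$ kills the spherical vectors in each case. Hence
$\Psi^1=P(y_1)P(y_2)\Psi^0$ is supported on regular $x$.

On the regular part of $B\backslash(H\times K_\q^n)$, the stabilizers in $H(F_\q)$ are unipotent. So the support
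of $\Psi^1$ is a disjoint union of $H(\cO_\q)$-orbits of small open sets, whose translates are disjoint or
equal and whose stabilizers have unit volume. Cutting off $\Psi^1$ to one set in each orbit gives an integral
$\Psi_\q$, supported on regular $x$, with $\int_{H(\cO_\q)}h\Psi_\q\,dh=\Psi^1$. Therefore adding $\q$ to the
set of bad places, with the vector $\Psi_\q$, multiplies $\cJ(\Theta(\Psi))$ by
\begin{equation}\label{tq}
\big(1-\nu(\q)^{-2}N\q^{\,n-\kappa}\big)\prod_{i=1,2}\big(y_i^2-a_\q(\fg)y_i+N\q^{\kappa-1}\big).
\end{equation}

For $\q\mid q_0$, apply this with $\nu=\chi\chi_0$. Then \eqref{tq} is a unit, because the order of $\nu(\q)$
modulo $\varpi$ is divisible by $\ell$, and $\ell\nmid2[M:\Q]$. For the other $\q$, apply it with
$\nu=\chi\chi_0\gamma_0^{\log_0}$, over the group ring of $\langle\gamma_0\rangle$. Then \eqref{tq} is a Laurent
polynomial in $\gamma_0^{\log_0(N\q)}$, of bounded degree and with unit extreme coefficients. It is
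non-degenerate by Proposition~\ref{sel}(a) and (b).

\emph{The universal character.} For each $v\in\Sigma$, choose a continuous map $d_v\colon H(F_v)\to K_v^\times$
with $d_v(n(b)m(a)h)=\bar a^{-1}d_v(h)$. Multiplication by $\nu'(N_{K/F}d_v(h))$ turns a vector for $\nu$ into
a vector for $\nu\nu'$, with the same support. In this way we extend all the $\Psi_v$ to the universal character.
Then (i) and (ii) hold, and $D_m$ is integral by Lemmas~\ref{Theta} and~\ref{J}. Modulo $(T_1,\dots,T_s)$, the
element $D_m$ is the product of the factors \eqref{tq} for $\q\nmid q_0$ with an element of unit augmentation.
This proves (iii).
\end{proof}

\subsection{The Klingen Eisenstein series}
Fix $n$, $\kappa$ and $\Psi$ as in Proposition~\ref{nondeg}. Specialize them at characters $\psi_m$ as in
Theorem~\ref{main}. Embed $G_n\times H$ in $G_{n+1}$, and let $P$ be the Siegel parabolic of $G_{n+1}$.
Consider sections $\sF=\bigotimes\sF_v$ with
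$$\sF(n(b)m(a)g)=\xi(\det\bar a)^{-1}\sF(g),$$
spherical outside $\Sigma$ and equal to $J(g,i)^{-1}$ at infinity. Let $\mathbf E(\sF)$ be the Siegel Eisenstein
series, and put
\begin{equation}\label{pull}
\cE(g)=\frac{c_0\cdots c_n}{\cP_\fg}\int_{H(F)\backslash H(\A)}\mathbf E(\sF)(g,h)\,\overline{\varphi(h)}\,dh .
\end{equation}
This is a form of weight $\kappa$ on $G_n$.

We recall the Fourier--Jacobi coefficient of index $1_n$ of $\mathbf E(\sF)$; see \cite{Ik}, and
\cite[\S11]{SU} for $n=2$. Only the Lagrangians which meet the standard isotropic $n$-plane of $G_n$ trivially
contribute. They form an open subset of $P\backslash G_{n+1}$, parametrized by the elements $w_nn(Y)u(x)h$.
Here $w_n$ is the Weyl element of $G_n$, the matrix $Y$ is hermitian of size $n$, the element $u(x)$ lies in the
Heisenberg group, and $(h,x)$ is taken modulo $B$. The coefficient is $\sum_\gamma\sum_x\prod_v\Psi_v(\gamma h,x)$,
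where
\begin{equation}\label{FJ}
\Psi_v(h,x)=\int\sF_v\big(w_n\,n(Y)\,u(x)\,h\big)\,\mathbf e(-\tr Y)\,dY .
\end{equation}
For $v\notin\Sigma$, this is a multiple of the spherical vector of $\mathcal V_v$, or of the holomorphic vector
if $v\mid\infty$. The multiple is $\Psi_v(1,0)$, a non-degenerate Fourier integral on $G_n$. By
\cite[\S\S18--19]{Sh} it equals
$$\prod_{i=0}^{n-1}L_v(\kappa-i,\nu^{-2}\alpha^i)^{-1}\quad(v\nmid\infty),\qquad\qquad
\prod_{i=0}^{n-1}\frac{(2\pi)^{\kappa-i}}{\Gamma(\kappa-i)}\quad(v\mid\infty),$$
the second up to a unit. These factors cancel $c_0\cdots c_{n-1}$.

For $v\in\Sigma$, choose $\sF_v$ with compact support in this open set, such that \eqref{FJ} is the vector of
Proposition~\ref{nondeg}. To do so, trivialize the fibration in $Y$ and cut off by a small lattice. The
resulting $\sF_v$ has values in $\Zb$. For $v\in S$, it is a Laurent polynomial in $\psi_m(Nv)$ with
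coefficients independent of $m$, when restricted to a maximal compact subgroup. With these choices,
\begin{equation}\label{top}
c(1_n,1;\cE)\sim\psi_m(D_m).
\end{equation}

Let $\Phi$ be the Siegel operator. For $1\le j\le n$ and $g\in G_n(F_\Sigma)$, put
$\cE_{j,g}=\Phi^{n-j}(g\cE)$. By absolute convergence, $\cE_{j,g}$ is given by \eqref{pull}, with the Siegel
Eisenstein series on $G_{j+1}$ of the restriction of $g\sF$. By the pull-back formula \cite[\S22]{Sh}, it is a
Klingen Eisenstein series, induced from $\xi$ and $\varphi$ on the Levi subgroup $\GL_{j-1}(K)\times H$. So it
is an eigenform outside $\Sigma$. Its Hecke polynomials, including those at $p$, are those of
\begin{equation}\label{rhoj}
\varrho_j=\rho_\fg|_{\cG_K}\ \oplus\ \bigoplus_{i=1}^{j-1}\nu\chi_p^{\kappa-1-i}\ \oplus\
\bigoplus_{i=1}^{j-1}\nu^{-1}\chi_p^{i}.
\end{equation}
Let $\mu_j$ be the least valuation of a coefficient of $\cE$ of rank at most $j$. By the Iwasawa decomposition,
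it is also the least valuation of a coefficient of one of the forms $\cE_{j,g}$.

\begin{lem}\label{bottom}
We have $\mu_n\le o(1)$ and
$\mu_1\ge\val\big(\Lambda(\fg\otimes\nu,1)\Lambda(\fg\otimes\nu\alpha,1)/\cP_\fg\big)-o(1)$.
\end{lem}

\begin{proof}
The first inequality follows from \eqref{top}. For $j=1$, the pull-back formula is the doubling integral
$$\cE_{1,g}(h_1)=\frac{c_0\cdots c_n}{\cP_\fg}\int_{H(\A)}\sF\big(\tau\,(1,h)\,g\big)\,\varphi(h_1h^\natural)\,dh .$$
Here $h^\natural$ is the conjugate of $h$ by $\diag(1,-1)$, and $\tau\in G_2(\cO_F)$ represents the open orbit,
with $J(\tau,\diag(z,z'))=(z+z')^\kappa$. We examine the local integrals.

At a real place, the reproducing kernel formula gives $\pi/(\kappa-1)$, up to a unit. At a finite place
$v\notin\Sigma$, the unramified computation \cite{LR} gives
$$\frac{L_v(\fg\otimes\nu^{-1},\kappa-1)\,L_v(\fg\otimes\nu^{-1}\alpha,\kappa-1)}
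{L_v(\kappa,\nu^{-2})\,L_v(\kappa-1,\nu^{-2}\alpha)} .$$
Together with $c_0c_1$, these places contribute
$\Lambda^\Sigma(\fg\otimes\nu^{-1},\kappa-1)\Lambda^\Sigma(\fg\otimes\nu^{-1}\alpha,\kappa-1)$. The Euler
polynomials at $\Sigma$ are integral. The $\varepsilon$-factors are units, as the conductors are prime to $p$.
By the functional equation, this product is an integral multiple of
$\Lambda(\fg\otimes\nu,1)\Lambda(\fg\otimes\nu\alpha,1)$.

In the same way, each remaining $c_i$ is an integral multiple of $L(1+i-\kappa,\nu^2\alpha^i)$. This value is
integral by Deligne--Ribet \cite{DR}, since the order of $\nu^2\alpha^i\omega^{\kappa-i}$ is divisible by $\ell$.

The point $w_nn(Y)u(x)h$ lies in the open orbit of $G_n\times H$ exactly when $x$ is regular. So for $v$ above
$Q_m$, the section $\sF_v$ has compact support in the open orbit. The local integral is then a finite
$\Zb$-linear combination of translates of $\varphi$.

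For $v\in S$, only finitely many $g_v$ matter, up to units and translation by $H$, and they are independent of
$m$. For each of them, the local integral is a rational function of $X=\psi_m(Nv)$ with values in a fixed
finite-dimensional space \cite{LR}. The coefficients of its Laurent expansion are finite $\Zb$-linear
combinations of translates of $\varphi$. After multiplication by a fixed polynomial in $\Zb[X]$ with a unit
coefficient, it becomes a Laurent polynomial with such coefficients. By \eqref{poly}, this costs only $o(1)$.

As the translates of $\varphi$ away from $p$ are integral, the lemma follows.
\end{proof}

\subsection{Congruences and Selmer groups}
In view of Lemma~\ref{bottom}, the next proposition completes the proof of Theorem~\ref{main}.

\begin{pro}\label{galois}
For $2\le j\le n$, we have $\mu_{j-1}-\mu_j\to0$.
\end{pro}

\begin{proof}
By descending induction on $j$, we may assume that $\mu_j$ is finite. Suppose that
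$\mu_{j-1}-\mu_j\ge\delta$ for infinitely many $m$, where $\delta$ is rational and $0<\delta\le\val\varpi$.
We keep only these $m$.

\emph{Step 1: the congruence.} Let $\fa\subset\Zb$ be the ideal of valuation $\delta$. A multiple of one of the
$\cE_{j,g}$ satisfies the hypotheses of Lemma~\ref{lift}. The image of $\cO[\zeta_m]$ in $\Zb/\fa$ is
$A_m=\F[T]/T^{N_m}$, where $T=\zeta_m-1$ and $N_m\to\infty$. We obtain a local component $\T$ of the Hecke
algebra over $\cO$ of cusp forms of some weight $\kappa'>4j$. We also obtain a homomorphism $\T\to A_m$ giving
the eigenvalues of \eqref{rhoj}. The ring $\T$ embeds in $\prod_\pi\overline\Q_p$.

Let $R$ be the $\T$-algebra generated by the image of $\prod_\pi\varrho_\pi$. It is finite over $\T$. By
Chebotarev's theorem and Amitsur's formula, the characteristic polynomials of the elements of $\T[\cG_K]$ have
coefficients in $\T$. They map to the characteristic polynomials of $\varrho_j$ over $A_m$.

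\emph{Step 2: the places above $p$.} Say that the characters in the first sum of \eqref{rhoj} are of type $Z$,
and those in the second of type $Z'$. For $w\mid p$, let $\rb^+$ and $\rb^-$ be the sub and quotient characters
of $\rb_\fg|_{\cG_{K_w}}$. They differ on inertia. Choose $\sigma_w\in\cG_{K_w}$, of pro-order prime to $p$,
with $\chi_0(\sigma_w)\ne1$ and $\rb^+(\sigma_w)\ne\rb^-(\sigma_w)$. By the choice of $\ell$, the residual
eigenvalues of $\sigma_w$ on $\rb^+$, on $\rb^-$, on type $Z$ and on type $Z'$ form four disjoint sets. Let
$e_w^+\in R$ be the projector onto the eigenvalues of $\rb^+$ and of type $Z$. For one fixed place $w$, let $e$
be the projector onto those of type $Z$. These are polynomials in $\sigma_w$ which are independent of $m$.

Put $q=Nw$. The operators $T_{w,1},\dots,T_{w,j}$ are units in $\T$, because $\fg$ is ordinary. So the first $j$
Newton slopes of $\varrho_\pi$ at $w$ are the Hodge slopes $0,\dots,j-1$ of \eqref{HT}. The corresponding
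Frobenius eigenvalues are $q^{i-1}u_i$, with $u_i$ congruent to $T_{w,i}/T_{w,i-1}$. By weak admissibility,
$\varrho_\pi|_{\cG_{K_w}}$ has a quotient of dimension $j$ which is a successive extension of the corresponding
characters. Their reductions are those of $\rb^-$ and of the characters of type $Z'$. Therefore
\begin{equation}\label{ord}
e_w^+\varrho_\pi\text{ is stable under }\cG_{K_w},\text{ with Hodge--Tate weights }\kappa'-j,\dots,\kappa'-1 .
\end{equation}

\emph{Step 3: a large module.} We claim that $(1-e)Re$ is a faithful $\T$-module. Otherwise $e\varrho_\pi$ is a
subrepresentation of dimension $j-1$ for some $\pi$. Its residual constituents are of type $Z$, so it lies in
$e_w^+\varrho_\pi$ for every $w\mid p$. Its determinant is then an algebraic Hecke character, with all weights
at least $(j-1)(\kappa'-j)$. So at a split unramified place of norm $q$, some Frobenius eigenvalue has complex
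absolute value at least $q^{\kappa'-j}$. As $\pi$ is unitary, this absolute value is at most
$q^{(\kappa'-1)/2+(2j-1)/2}$. This contradicts $\kappa'>4j$, and proves the claim.

Thus $\Fitt_\T((1-e)Re)=0$. Put $\mathcal M_m=Re\otimes_\T A_m$. Then $(1-e)\mathcal M_m$ has zero Fitting ideal
over $A_m$, so its length is at least $N_m$.

On the other hand, $\dim(R\otimes_\T\F)$ is bounded. Indeed, $\#\Sigma$ is constant, so the groups of extensions
between the residual constituents have bounded dimension. Hence the algebra $R\otimes_\T\F$ has a bounded number
of generators. It satisfies the identities of matrices of size $2j$, and each of its elements satisfies a monic
equation of degree $2j$. Shirshov's height theorem \cite{Shi} then bounds its dimension. So $\mathcal M_m$ is
spanned over $A_m$ by a bounded number of elements $ge$, with $g\in\cG_K$.

\emph{Step 4: the limit.} Fix a non-principal ultrafilter $\mathcal U$. Put
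$$\mathcal M=\varprojlim_t\ \prod_{\mathcal U}\mathcal M_m/T^t,\qquad \mathbf V=\mathcal M[1/T],\qquad
\mathbf G=\prod_m\cG_K .$$
By Step 3, $\mathbf V$ is a finite-dimensional representation of $\mathbf G$ over $\F((T))$. It is generated by
$e\mathbf V$, and $(1-e)\mathbf V\neq0$. The representations \eqref{rhoj} have a limit $\boldsymbol\varrho$ over
$\F((T))$. By the Cayley--Hamilton identity, the kernel of $\boldsymbol\varrho$ in the group algebra acts on
$\mathbf V$ by nilpotent operators. So every simple subquotient of $\mathbf V$ is a constituent of
$\boldsymbol\varrho$.

Let $Y$ be a simple quotient of the submodule generated by $(1-e)\mathbf V$. It is either $\rb_\fg$ or of type
$Z'$. Pushing out gives a quotient $\mathbf V'$ of $\mathbf V$ which contains $Y$, such that all constituents of
$\mathbf V'/Y$ are of type $Z$. As $e\mathbf V'$ generates $\mathbf V'$, the submodule $Y$ is not a direct summand.
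Take a minimal submodule containing $Y$ in which $Y$ is not a summand. Divide it by a complement of $Y$ in a
maximal proper submodule containing $Y$. We obtain a non-split subquotient
$$0\to Y\to\mathbf V''\to Z\to0$$
of $\mathbf V$, with $Z$ a character of type $Z$. Put $Y^-=\rb^-$ if $Y=\rb_\fg$, and $Y^-=Y$ otherwise. By
\eqref{ord}, the subspace $e_w^+\mathbf V''$ is stable under $\prod_m\cG_{K_w}$. It surjects onto $Z$, and meets
$Y$ in the kernel of $Y\to Y^-$. So the push-out of the extension to $Y^-$ splits locally at every $w\mid p$.

\emph{Step 5: the contradiction.} Choose a stable lattice in $\mathbf V''$ which is a subquotient of
$\mathcal M$. Let $b(g)=(1-e)ge$ be the associated cocycle. Fix $t$. For $\mathcal U$-almost all $m$, the
reduction of the lattice modulo $T^t$ is a $\cG_K$-subquotient of $\mathcal M_m$. It is therefore unramified
outside $\Sigma$ and $p$.

By Step 4 and Shapiro's lemma, $b$ modulo $T^t$ defines a class in the Selmer group of one of the representations
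\eqref{W}, tensored with $\F[T]/T^t$. Here $\Delta_m$ acts as in Corollary~\ref{bounded}, with $u=-1$ or $u=-2$.
By that corollary and d\'evissage, the class is killed by $T^C$, with $C$ independent of $m$ and $t$. The cocycle
$b$ vanishes at the element $\sigma_w$ defining $e$, and $\sigma_w$ has no non-zero fixed vector in the coefficient
module. Hence $T^Cb\equiv0\pmod{T^t}$. As $t$ is arbitrary, $b=0$, and the extension splits. This contradiction
proves the proposition.
\end{proof}

\section{The integral period relations}

\subsection{Non-vanishing of twisted $L$-values}

\begin{proof}[Proof of Theorem~\ref{C}]
Choose a large weight $\kappa$ and a form $\fg$ for each $\ff$. By Lemma~\ref{line}, choose characters $\psi_m$
adapted to all the sequences in Theorem~\ref{main}, for all the triples at once. Fix a triple, and let $\epsilon$
be the sign of $\chi$. Then
\begin{equation}\label{three}
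\val L^*(\fg\otimes\nu)+\val L^*(\fg\otimes\nu\alpha)+
\val\frac{\Omega_\fg^\epsilon\Omega_\fg^{-\epsilon}}{\cP_\fg}\le o(1).
\end{equation}
By \eqref{poly}, the valuations of $L^*$ and $D^*$ differ by $o(1)$. So the first two terms are at least $-o(1)$,
by \eqref{int}. The third is non-negative, by Lemma~\ref{poinc}. Hence all three tend to zero. By
Lemma~\ref{weight}(ii), \eqref{int} and \eqref{poly}, we get $\val L^*(\ff\otimes\nu)\to0$. The characters
$\chi_0\psi_m$ therefore have the required property.
\end{proof}

\begin{cor}\label{indep}
If $p$ is admissible for $\ff$, then $\Omega_\ff^\epsilon\Omega_\ff^{-\epsilon}$ is independent of $\epsilon$, up
to a unit.
\end{cor}

\begin{proof}
Apply the preceding proof to quadratic characters $\chi$ of all signs. The third term of \eqref{three} does not
depend on $m$, so it is zero. Thus $\eta_\fg^\epsilon\sim\eta_\fg$ for all $\epsilon$. Now use
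Lemmas~\ref{weight}(i) and~\ref{poinc}.
\end{proof}

\subsection{Base change}

\begin{thm}\label{BC}
Let $F/F_0$ be an extension of totally real fields, with Galois closure $\widetilde F$. Let $\ff$ be a newform
over $F_0$ which has base changes to $F$ and $\widetilde F$. Assume that $p$ is admissible for $\ff$ and for
$\ff_{\widetilde F}$. Let $\epsilon$ be a sign for $F_0$, and write $\epsilon$ also for its pull-back to $F$. Then
$$\Omega_{\ff_F}^\epsilon\sim(\Omega_\ff^\epsilon)^{[F:F_0]}.$$
\end{thm}

\begin{proof}
Choose a quadratic character $\chi$ of $F_0$ of sign $\epsilon$, unramified at $p$. Consider the fields $F_0$, $F$
and $\widetilde F^C$, where $C$ runs over the cyclic subgroups of $\Gal(\widetilde F/F_0)$. For each such field $L$
the base change $\ff_L$ exists, by cyclic descent in the last case, and $p$ is admissible for it. Put
$$w(L)=\val\Omega_{\ff_L}^\epsilon-\frac{\val\Omega^\epsilon_{\ff_{\widetilde F}}}{[\widetilde F:L]}.$$
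Apply Theorem~\ref{C} to all the triples $(L,\ff_L,\chi\theta)$, where $\theta$ is a character of
$\Gal(\widetilde F/L)$. For each of them, $\val\Lambda(\ff_L\otimes\chi\theta\psi_m,1)$ tends to
$\val\Omega^\epsilon_{\ff_L}$.

If $L=\widetilde F^C$, then
$$\Lambda(\ff_{\widetilde F}\otimes\chi\psi_m,1)=\prod_\theta\Lambda(\ff_L\otimes\chi\theta\psi_m,1).$$
Letting $m\to\infty$ gives $w(\widetilde F^C)=0$. For $L=F_0$ or $F$, Artin's induction theorem gives integers
$a\neq0$ and $a_C$ with
$$a\Ind_L^{F_0}1=\sum_Ca_C\Ind_{\widetilde F^C}^{F_0}1 .$$
The corresponding identity of $L$-values gives $a\,w(L)=\sum a_C\,w(\widetilde F^C)=0$. Hence $w(F)=w(F_0)=0$,
which implies the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
As in Section~\ref{setting}, the representation $\rb_f$ has non-solvable image over the Galois closure
$\widetilde F$. So $p$ is admissible for $f$, $f_F$ and $f_{\widetilde F}$. Part (i) is Theorem~\ref{BC} with
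$F_0=\Q$. Part (ii) follows from (i) and Corollary~\ref{indep}.
\end{proof}

\subsection{Relation to the Bloch--Kato conjecture}

\begin{proof}[Proof of Theorem~\ref{B}]
The restriction of $\rho_f$ to $F$ is $N$-minimal, and $\rb_f$ is irreducible over $F(\mu_p)$. Under our hypotheses,
the Taylor--Wiles method gives
$$\Fitt_\cO\Sel_F(\Ad\rho_f)=
\Big(\frac{\Gamma(\Ad f,1)^dL(\Ad f_F,1)}{\Omega_{f_F}^\epsilon\Omega_{f_F}^{-\epsilon}}\Big);$$
see \cite[\S\S4.3--4.5]{TU} and \cite{Dim}. The first formula follows from Theorem~\ref{A}(ii).

If $F/\Q$ is Galois of degree prime to $p$, the hypotheses pass to all subfields $L$. By Shapiro's lemma, the
second formula then holds for $\sigma=\Ind_L^\Q1$. The valuations of its two sides are additive in $\sigma$. By
Artin's theorem, a multiple of any rational character is an integral combination of these permutation characters.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{EC}]
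Let $f$ be the newform of $E$. For all but finitely many $p$, the representation $E[p]$ is surjective \cite{Se72}
and ramified at every bad prime, and $2\pi\Omega_f^\pm\sim\Omega_E^\pm$. The primes with $a_p\in\{0,\pm1\}$ have
density zero \cite{Se81}. Let $\widetilde d$ be the degree of the Galois closure of $F$. For each integer $a$ with
$2\le|a|\le2\sqrt x$, the number $a^{2\widetilde d}-1$ has $O(\log x)$ prime factors. So the remaining condition
on $a_p$ excludes only $O(\sqrt x\log x)$ primes up to $x$. Theorem~\ref{B} therefore applies to a set of primes of
density one. Since $\Gamma(\Ad f,1)\sim\pi^{-3}$, it gives the stated formula.
\end{proof}

\end{document}
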